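\documentclass[aps,preprint]{revtex4}
\usepackage{amsmath}
\begin{document}
\title{Finite-Size Effects of the Three-Dimensional $\phi^4$ Model\\ in a Domain of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The one-component $\phi^4$ model in three dimensions is constructed with Dirichlet boundary conditions on an arbitrary bounded open set, for every coupling and for temperatures above, at and below the bulk critical point. The boundary need not be regular, and only the bulk mass counterterm is required. The local susceptibility is shown to be comparable to the torsion function of the domain. The change of any correlation function under a change of shape is bounded by the change of that function. The perturbation series in coordinate space is proved to be finite and asymptotic to all orders, with errors uniform in the shape, whenever its Gaussian part is stable.
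\end{abstract}
\maketitle

The rounding of a phase transition in a finite sample depends on the size of the sample, on its shape and on its boundary conditions [1]. Within the $\phi^4$ model this dependence is usually calculated by separating the lowest Fourier mode and expanding in the others [2], which is practical only for simple geometries. Yang and Cai [3] proposed to expand in coordinate space instead, with the Dirichlet Green's function of the sample as propagator. They argued that the expansion then has the same form for any shape and that the correlation functions need no renormalization. The second assertion fails in three dimensions, where the Green's function is infinite at coinciding points. Even after the bulk subtraction, the tadpole diverges as the wall is approached. For flat or smooth walls such terms are handled by the renormalization theory of Ref.~[4], which relies on the short-distance form of the propagator near the wall.

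Rigorous results are also tied to special geometries. General regions have long been accessible in two dimensions [5]. In three dimensions the model was constructed in Ref.~[6], and Park [7] treated Dirichlet conditions in a box. Brydges, Fr\"ohlich and Sokal [8] gave a construction by skeleton inequalities, which Bovier and Felder [9] extended to prove that the bulk perturbation series is asymptotic. More recently, Gerencs\'er and Hairer [10] solved the Langevin equation for short times in a cube with Dirichlet conditions, and Barashkov and Gunaratnam [11] constructed the measure on a cylinder with flat ends. Ivanov [12] studied the renormalization on smooth manifolds with a product boundary. We know of no construction on a general three-dimensional domain, and of no estimate uniform in the shape.

In this Letter we obtain both. The new point is that every singular term produced by the wall is bounded by the probability that a random walk is absorbed there. Since a walk is absorbed only once, these terms can be summed with no information about the geometry. The continuity argument that we use is that of Ref.~[8], and the passage from large mass to all temperatures follows an idea of Ref.~[13].

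Take a lattice of spacing $a$ on a torus of side $\ell\ge1$, and write $\int dx$ for $a^3\sum_x$. Except in one rescaling step, $\ell=1$ and $a=2^{-j}$. The weight is $e^{-H}$, with
\begin{gather}
H=\int dx\left[\frac12(\nabla\phi)^2+\frac{\gamma_a+V(x)}2\phi^2+\frac u{4!}\phi^4\right],\\
\gamma_a=\gamma-\frac u2C(0)+\frac{u^2}6\int dx\,C(x)^3,\qquad C=(-\nabla^2+1)^{-1}.
\end{gather}
The real number $\gamma$ measures the temperature, and $\gamma=0$ is the unperturbed bulk critical point. The counterterm does not depend on the \emph{wall} $V$, which is any function with values in $[0,\infty]$. The value $\infty$ imposes $\phi=0$. Any bounded open set $\Omega$ fits in the unit torus in suitable units. Its wall $V_\Omega$ is $0$ at the sites $x$ with $x+[-a,a]^3\subset\Omega$, and $\infty$ elsewhere.

Let $S_n=\langle\phi(x_1)\cdots\phi(x_n)\rangle$ and $S=S_2$. The local susceptibility is $\sigma=S1=\int dy\,S(\cdot,y)$. We compare these with the free quantities
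\begin{equation}
A=-\nabla^2+V+1,\quad G=A^{-1},\quad w=G1,\quad
{\cal T}(V)=\int w=\max_f\Big[2\int f-(f,Af)\Big].
\end{equation}
Here $w$ is the (massive) torsion function. In the continuum, ${\cal T}(\Omega)$ is the maximum of ${\cal J}(f)=2\int f-\|f\|_{H^1}^2$ over $H^1_0(\Omega)$, and $w_\Omega$ is the maximizer. The propagator of Ref.~[3] is $D=(-\nabla^2+V+\gamma)^{-1}$. We shall prove three statements.

(I) \emph{For every $u>0$ and every real $\gamma$, with constants $c$ that depend only on $u,\gamma,n$ and not on $a$ or the walls,}
\begin{gather}
|S(x,y)-G(x,y)|\le c,\qquad c^{-1}w\le\sigma\le c\,w,\label{point}\\
\|S_n^V-S_n^{V'}\|_1\le c\,[{\cal T}(V)-{\cal T}(V')]\qquad(V\le V').\label{lip}
\end{gather}

(II) \emph{For every open $\Omega$, every $u>0$ and every real $\gamma$, the $S_n$ with wall $V_\Omega$ converge weakly as $a\to0$ to the moments $S_n^\Omega$ of a probability measure $\mu_\Omega$. Moreover}
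\begin{equation}
\|S_n^\Omega-S_n^{\Omega'}\|_1\le c\,\|w_\Omega-w_{\Omega'}\|_{H^1}^2,\label{shape}
\end{equation}
\emph{and $\mu_\Omega=\mu_{\Omega'}$ if and only if $w_\Omega=w_{\Omega'}$.}

(III) \emph{Suppose that for some number $B$}
\begin{equation}
-\nabla^2+V+\gamma\ \text{\emph{is positive definite}},\qquad D1\le B,\qquad|\gamma|\le B.\label{hyp}
\end{equation}
\emph{Then the Feynman coefficients $S_{n,k}$ are bounded in $L^1$ uniformly in $a$ and $V$, and for $u\le u_0(B)$ and every $N$}
\begin{equation}
\Big\|S_n-\sum_{k=0}^Nu^kS_{n,k}\Big\|_1\le c(B,n,N)\,u^{N+1}.\label{asym}
\end{equation}
\emph{The expansion holds for $\mu_\Omega$ whenever $\gamma>-\lambda_1(\Omega)$, where $\lambda_1$ is the lowest Dirichlet eigenvalue of $-\nabla^2$.}

We use four known results. The first two hold for any ferromagnetic $\phi^4$ model with site-dependent real masses.

(a) The Griffiths and Gaussian inequalities [14] give $0\le S_n\le$ the Wick sum formed with $S$, and
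\begin{equation}
0\le-\frac{\delta S_n}{\delta V(z)}=\frac12\langle\phi(x_1)\cdots\phi(x_n);\phi(z)^2\rangle
\le\sum_{i<j}S(x_i,z)S(x_j,z)\,S_{n-2},\label{gauss}
\end{equation}
where $x_i,x_j$ are omitted from $S_{n-2}$.

(b) A skeleton graph has no vacuum part or self-energy insertion and carries $S$ on its lines. The partial sums of the skeleton series for $S_n$ are alternately upper and lower bounds [8,9]. In particular [8],
\begin{gather}
\langle\phi(z)^3\phi(y)\rangle=3S(z,z)S(z,y)-u\int dv\,S(z,v)^3S(v,y)+\rho_y(z),\label{skel}\\
0\le\rho_y\le\tfrac32u^2\,\Gamma S_y,\qquad\Gamma(z,v)=S(z,v)\int dv'\,S(z,v')^2S(v',v)^2.\nonumber
\end{gather}
Here and below $S_y=S(\cdot,y)$, and likewise for other kernels.

(c) For $V=0$ and $\int f=0$, one has $\langle e^{(f,\phi)}\rangle\le e^{(f,(-\nabla^2)^{-1}f)/2}$ [15]. Hence $\hat S(k)\le1/\epsilon(k)$ for $k\ne0$, where $\epsilon(k)\ge c|k|^2$ is the symbol of $-\nabla^2$.

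(d) On the unit torus with $V=0$, the susceptibility is bounded uniformly in $a$ for all $u$ and $\gamma$ [13,16]. For each $u$ the measures converge weakly as $a\to0$ for at least one value $\gamma=\gamma_*$ [7,17]. The conventions for $\gamma_a$ in these papers differ by convergent shifts of $\gamma$, which are harmless by Eq.~(\ref{gauss}).

Together, (c) and (d) bound $\int dx\,S(x,0)^2$ for $V=0$. In the proofs of the lattice estimates we take $V$ finite. Infinite values follow by a limit on the fixed lattice.

Let us begin with the free Green's function. In this part the constants are absolute, and in particular independent of $\ell$. Let $P_t=e^{-tA}$ have kernel $p_t$, and let $p^0_t$ be the kernel for $V=0$. Then
\begin{equation}
0\le p_t\le p_t^0\le c\,t^{-3/2}e^{-t/2},\qquad P_t1\le e^{-t},\qquad G=\int_0^\infty P_t\,dt.
\end{equation}
It follows that $G\le C$, that $w\le1$, that $\|C\|_p\le c(p)$ for $p<3$, and that the operator product $GG$ has a bounded kernel. In a product of factors $G$, keep the heat kernel with the shortest time and bound the others by $ct^{-3/2}$. This gives
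\begin{equation}
G(x,y)^2\le c\int_0^\infty\frac{ds}{\sqrt s}\,p_s(x,y),\qquad
G(x,y)^3\le c\int_0^\infty\frac{ds}{s}\,p_s(x,y).\label{powers}
\end{equation}
Source terms will be measured in a norm of Kato type [18] and in a weighted version of it,
\begin{equation}
\|g\|_*=\sup G|g|,\qquad\|g\|_w=\sup\frac{G|g|}{w}.
\end{equation}
Clearly $\|g\|_*\le\|g\|_w\le\|g\|_\infty$ and $\|g\|_*\le c\|g\|_2$.

The bulk counterterm leaves two nonnegative potentials uncancelled,
\begin{equation}
W_1(z)=C(0)-G(z,z),\qquad W_2(z)=\int dv\,[C(z-v)^3-G(z,v)^3].
\end{equation}
Let $q_t=1-P_t1$ be the probability that the walk generated by $-A$ is absorbed before time $t$. We claim that
\begin{equation}
W_1+W_2\le c\,\kappa,\qquad\kappa=\int_0^\infty dt\,t^{-3/2}q_t.\label{kappa}
\end{equation}
For $W_1$ this follows from
\[
(p^0_{2t}-p_{2t})(z,z)=\int dv\,[(p_t^0-p_t)(p^0_t+p_t)](z,v)\le c\,t^{-3/2}q_t(z).
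\]
For $W_2$, Eq.~(\ref{powers}) with $V=0$ shows that the convolution of $C(x)^2$ with $C$ is at most $c\int ds\sqrt s\,p_s^0\le c(C+1)$. Since $C-G=GVC$ and $\int dy\,G(z,y)V(y)\le1$,
\[
W_2(z)\le3\int dv\,C(z-v)^2(C-G)(z,v)\le c\int dy\,G(z,y)V(y)[C(y-z)+1]\le c[W_1(z)+1].
\]
As $q_t\ge1-e^{-t}$, the function $\kappa$ is bounded below, and the claim follows.

Although $\kappa$ is not bounded uniformly in $a$, it satisfies
\begin{equation}
\|\kappa\|_*\le c,\qquad\|\kappa G_y\|_*\le c,\qquad\|\kappa w\|_w\le c.\label{three}
\end{equation}
The first bound follows from the identity $Gq_t=\int_0^tP_s1\,ds\le\min(t,1)$. For the second, put $h(s)=P_s1(x)$, which decreases from $1$ to $0$. By Eq.~(\ref{powers}),
\begin{align*}
\int dz\,G(x,z)^2\kappa(z)&\le c\int_0^\infty\!\!\int_0^\infty\frac{ds\,dt}{s^{1/2}t^{3/2}}\,[h(s)-h(s+t)]\\
&=c\int_0^\infty d\tau\,[-h'(\tau)]\int_0^\tau\frac{2\,ds}{\sqrt{s(\tau-s)}}=2\pi c.
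\end{align*}
The Schwarz inequality then bounds $G(\kappa G_y)(x)$.

For the third, let the walk $X$ have lifetime $\zeta$, and put $M_s=\int_0^sq_t(X_\tau)d\tau$. The operator $O:f\mapsto G(q_tf)$ has norm at most $t$ on bounded functions. Kac's moment formula [18] reads $E\int_0^\zeta M_s^k\,ds=k!\,O^kw$. H\"older's inequality between $k=0$ and $k=3$ therefore gives $G(q_tw)\le2t\,w^{2/3}$. Now use $G=\int_0^tP_s\,ds+P_tG$, together with $P_sw\le w$ and $P_t1\le w/t$. For $t\le1$ we obtain
\begin{equation}
G(q_tw)\le tw+2t\,(P_tw)^{2/3}(P_t1)^{1/3}\le3t^{2/3}w.
\end{equation}
For $t\ge1$ we have $G(q_tw)\le w$. Integration against $t^{-3/2}$ completes the proof of Eq.~(\ref{three}).

The subtracted sunset graph acts as the operator
\begin{equation}
Kf(z)=\int dv\,G(z,v)^3[f(v)-f(z)].
\end{equation}
We shall show that
\begin{equation}
\|KGg\|_*\le c\|g\|_*,\qquad\|KGg\|_w\le c\|g\|_w,\qquad\|KG_y\|_*\le c.\label{K}
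\end{equation}
By Eq.~(\ref{powers}), $|Kf|\le c\int ds\,s^{-1}J_sf$, where $J_sf(z)=\int dv\,p_s(z,v)|f(v)-f(z)|$. The trivial bound $J_sf\le P_s|f|+e^{-s}|f|$ gives
\begin{equation}
\|J_sf\|_*\le2e^{-s}\|f\|_*,\qquad\|J_sf\|_w\le2e^{-s}\|f\|_\infty,\label{trivial}
\end{equation}
which disposes of $s\ge1$ in all three cases. For $s\le1$ and $f=Gg$, write
\[
\int dv\,p_s(\cdot,v)[f(v)-f]^2\le(P_sf^2-f^2)+2f\,(f-P_sf).
\]
The operator $G$ maps the first bracket to $-\int_0^sP_\tau f^2d\tau\le0$. Also $f-P_sf=\int_0^sP_\tau g\,d\tau$, and $GP_\tau|g|\le G|g|$. The Schwarz inequality thus yields
\begin{equation}
GJ_s(Gg)\le\big(2s\,w\,\|g\|_*\,G|g|\big)^{1/2}.\label{J}
\end{equation}
This proves the first two bounds. For the third, split
\[
G_y=Gp_\tau(\cdot,y)+\int_0^\tau p_t(\cdot,y)\,dt,\qquad\tau=\sqrt s.
\]
Since $\|p_t(\cdot,y)\|_*\le ct^{-1/2}$, Eq.~(\ref{J}) for the first piece and Eq.~(\ref{trivial}) for the second give $\|J_sG_y\|_*\le cs^{1/4}$. This is integrable against $ds/s$.

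We now turn on the interaction under the condition (\ref{hyp}), with constants depending only on $B$. Put $F=S-G$, and let $\Theta$ have the kernel $S(z,v)^3-G(z,v)^3$. Inserting Eq.~(\ref{skel}) into the equation of motion gives
\begin{gather}
(-\nabla^2+V+\gamma)S_y=\delta_y+r_y,\label{SD}\\
r_y=\frac u2[W_1-F(z,z)]S_y+\frac{u^2}6[K-W_2+\Theta]S_y-\frac u6\rho_y,\nonumber
\end{gather}
where $z$ is the argument of $r_y$. Thus $F_y=Gg_y$ with $g_y=(1-\gamma)S_y+r_y$. Define
\[
\alpha=\sup_y\|g_y\|_*,\qquad\beta=\|A\sigma\|_w,
\]
so that $|F|\le\alpha$ and $\sigma\le\beta w$.

Assume for the moment that $\alpha,\beta\le\Lambda$ and $u\le1$. From $S\le C+\Lambda$ and $S1\le\Lambda$ we see that $\int dv\,S(z,v)^p$ is bounded for $1\le p<3$. The symmetric kernel $\Theta$ then has bounded absolute row integrals, since $|\Theta|\le2\Lambda(S^2+G^2)$ pointwise. So does $\Gamma$. Indeed, its integrand is at most the product of the $5/2$ powers of the two largest of its three propagators, and any two of them form a tree. Hence $\Theta$ and $\Gamma$ are bounded on $L^2$ and on $L^\infty$. The remaining terms of $r_y$, and of $\bar r=\int dy\,r_y$, are covered by Eqs.~(\ref{kappa}), (\ref{three}) and (\ref{K}), with $S_y=G_y+Gg_y$ and $\sigma=G(A\sigma)$. The result is
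\begin{equation}
\|r_y\|_*+\|\bar r\|_w\le c(\Lambda)\,u.\label{r}
\end{equation}

The kernel $D$ is nonnegative, and $D=G+(1-\gamma)DG$. Hence $\|Df\|_\infty\le c\|f\|_*$ and $\|D_y\|_*\le c$. Equation (\ref{SD}) gives
\begin{equation}
g_y=(1-\gamma)(D_y+Dr_y)+r_y,\qquad A\sigma=1+(1-\gamma)(D1+D\bar r)+\bar r.\label{fix}
\end{equation}
Therefore $\alpha,\beta\le\Lambda_0+c(\Lambda)u$, where $\Lambda_0$ depends only on $B$ and also bounds $\alpha,\beta$ at $u=0$. Choose $\Lambda=\Lambda_0+1$, and $u_0\le1$ with $c(\Lambda)u_0<1$. On a fixed lattice $\alpha$ and $\beta$ are continuous in $u$, so they cannot reach $\Lambda$ for $u\le u_0$. The assumption is thus justified. Since $\sigma-D1=G\bar r+(1-\gamma)GD\bar r$, we have proved
\begin{equation}
|S-G|\le\Lambda,\qquad|\sigma-D1|\le c\,u\,w\qquad(u\le u_0),\label{weak}
\end{equation}
for all $a$, all $V$ obeying (\ref{hyp}), and all $\ell\ge1$.

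The expansion to any order follows on the unit torus, where $G$ and $S$ are at most $c/(|x-y|+a)$. By the power counting theorem [19], a graph with such lines has an integral bounded uniformly in $a$ if every set of $k\ge2$ vertices spans fewer than $3(k-1)$ lines. At least two half-lines leave any set of $k$ quartic vertices, so it spans at most $2k-1$ lines. Apart from self-loops, the only dangerous case is therefore a triple line. Skeleton graphs contain neither, so they are bounded in $L^1$.

By (b), $\rho_y$ is a finite sum of terms $u^k\Gamma_{\cal G}S_y$ with $k\ge2$, up to a remainder bounded by the terms of the next order. The kernel $\Gamma_{\cal G}$ is obtained from a connected four-point skeleton graph by joining three legs at $z$ and amputating the fourth. A triple line at $z$ would make the rest of the graph a self-energy insertion on the fourth leg. Thus none occurs for $k\ge2$, and $\Gamma_{\cal G}$ has bounded row and column integrals. Substituting $S=G+Gg$, we turn the first of Eqs.~(\ref{fix}) into
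\begin{equation}
g=(1-\gamma)D+\sum_{k=1}^Nu^k\Phi_k(g)+O(u^{N+1})\label{iter}
\end{equation}
in the norm $\sup_y\|g_y\|_*$. Each $\Phi_k$ is a polynomial map whose multilinear parts are bounded uniformly in $a$ and $V$. For $k=1,2$ this follows from Eqs.~(\ref{three}) and (\ref{K}), and for $k\ge3$ from power counting.

Each iteration of Eq.~(\ref{iter}) gains one power of $u$. Hence $S-G$ is a polynomial in $u$ with bounded coefficients, up to an error $O(u^{N+1})$ in the supremum norm. Inserting this into the skeleton inequalities for $S_n$ proves Eq.~(\ref{asym}). The coefficients are the Feynman coefficients, because the asymptotic series on a fixed lattice is unique. The first two terms are
\begin{equation}
S(x,y)=D(x,y)+\frac u2\int dz\,D(x,z)\,[C(0)-D(z,z)]\,D(z,y)+O(u^2).
\end{equation}
This replaces Eq.~(8) of Ref.~[3], in which the tadpole is unsubtracted and the symmetry factor should be $1/2$.

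At lower temperatures or stronger couplings the expansion is not available, but the bounds survive. Fix any $u$ and $\gamma$, and consider first the temperature $\gamma_1=3m^2/2\ge\gamma$ with $m$ large. Measuring lengths in units of $1/m$ gives the same model on a torus of side $m$, with wall $V/m^2$, coupling $u/m$ and temperature
\[
\gamma'=\frac32-\frac u{2m^2}[C(0)-C_m(0)]+\frac{u^2}{6m^2}\int dx\,[C(x)^3-C_m(x)^3].
\]
Here $C_m=(-\nabla^2+m^2)^{-1}$. The heat kernel bound gives $0\le C-C_m\le cm$, so $\gamma'=3/2+O((u+u^2)/m)$. For large $m$ we have $1\le\gamma'\le2$ and $u/m\le u_0(2)$. In the new units $w/2\le D1\le w$, so Eq.~(\ref{weak}) applies with $B=2$. In the old units $G_m=(-\nabla^2+V+m^2)^{-1}$ satisfies
\[
0\le G-G_m\le m^2GG\le cm^2,\qquad w/m^2\le G_m1\le w.
\]
Thus Eq.~(\ref{point}) holds at $\gamma_1$, for a large $m$ depending only on $u$ and $\gamma$.

Now lower the temperature from $\gamma_1$ to $\gamma$. Throughout this interval $S$ is bounded by the two-point function for $V=0$ at $\gamma$. Let $\chi$ be the bound on its susceptibility given by (d). Equation (\ref{gauss}) yields
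\begin{equation}
0\le-\partial_\gamma S\le SS\le c,\qquad0\le-\partial_\gamma\sigma\le S\sigma\le\chi\,\sigma.
\end{equation}
On integration, $S$ changes by a bounded amount and $\sigma$ by a factor between $1$ and $e^{\chi(\gamma_1-\gamma)}$. This proves Eq.~(\ref{point}) at all temperatures.

The dependence on the wall is now easy to control. Along the path $V_t=V+t(V'-V)$, the function $S_n$ decreases pointwise. By Eqs.~(\ref{gauss}) and (\ref{point}),
\begin{equation}
-\frac d{dt}\int S_n\le c\int(V'-V)\,\sigma^2\le c\int(V'-V)\,w^2=-c\,\frac d{dt}{\cal T}(V_t).
\end{equation}
This proves Eq.~(\ref{lip}) and completes (I). Two arbitrary walls can both be compared with their sum, so that
\begin{equation}
\|S_n^V-S_n^{V'}\|_1\le c\,[{\cal T}(V)+{\cal T}(V')-2{\cal T}(V+V')].\label{any}
\end{equation}

It remains to remove the lattice. We do this first for a soft wall $V=U$, where $U\ge0$ is a trigonometric polynomial. Let $\langle\cdot\rangle$ refer to $V=0$ and $\gamma=\gamma_*$. Put $U_*=U+\gamma-\gamma_*$, and let $Q$ be $\int U_*\phi^2$ minus its mean. We must show that $\langle Xe^{-Q/2}\rangle/\langle e^{-Q/2}\rangle$ converges for every polynomial $X$ in the Fourier modes.

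For $V=0$ we have $W_1=W_2=0$, and $F$ is bounded by Eq.~(\ref{point}). All terms of $g_y$ other than $KS_y$ are therefore bounded in $L^2$. That term is bounded in $L^2$ too, by (c) and because Eq.~(\ref{powers}) gives
\[
|\hat K(k)|\le c\int_0^\infty\frac{ds}s\,e^{-s}(1-e^{-s\epsilon(k)})=c\ln[1+\epsilon(k)].
\]
Since $\hat S=(1+\hat g)/(1+\epsilon)$, the bound (c) is nearly saturated at high momenta:
\begin{equation}
\eta_R=\sum_{|k|>R}\Big[\frac1{\epsilon(k)}-\hat S(k)\Big]\le cR^{-1/2}.
\end{equation}
Let $\Pi$ project on the modes $|k|>R$. For a trigonometric polynomial $Y\ge0$, put $b=\Pi Y\Pi$, and let $Z$ be $(\phi,b\phi)$ minus its mean. Writing $e^{(\phi,b\phi)}$ as a Gaussian average of linear exponentials and applying (c), we find for large $R$
\begin{equation}
\langle e^Z\rangle\le e^{-{\rm Tr}\,bS}\det\!\big[1-2b^{1/2}(-\nabla^2)^{-1}b^{1/2}\big]^{-1/2}
\le\exp\Big(\eta_R\int Y+\frac cR\Big).
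\end{equation}
The last step uses $\sum_{|k|>R}\epsilon(k)^{-2}\le c/R$. As $\langle Z\rangle=0$, we get $\langle e^Z-1-Z\rangle\le cR^{-1/2}$. Hence $Z\to0$ in probability as $R\to\infty$, uniformly in $a$.

Now $U_*$ is a difference of two such $Y$. Apart from the corresponding difference of two $Z$'s, $Q$ is a centered quadratic form in the modes $|k|\le R+\deg U$. These finitely many modes converge in law by (d), and their moments converge by (a). So the pair $(X,Q)$ converges in law.

For $0\le t\le1$, the second derivative of $\ln\langle e^{-tQ}\rangle$ is the variance of $Q$ with the additional potential $2tU_*$. By Eq.~(\ref{gauss}) it is at most $2\|U_*\|_\infty^2\int dx\,dy\,S(x,y)^2$, with $S$ taken for $V=0$ at the temperature $\gamma_*-2\|U_*\|_\infty$. Hence $\langle e^{-Q}\rangle\le c$, and $Xe^{-Q/2}$ is uniformly integrable. Since $\langle e^{-Q/2}\rangle\ge1$, convergence for soft walls follows.

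Let $\Omega$ now be any open set, and let $If$ be the multilinear interpolation of a lattice function $f$. Interpolation preserves $\int f$, and by convexity it does not increase $\int f^2$ or $\int(\nabla f)^2$. If $f$ vanishes where $V_\Omega=\infty$, then $If\in H_0^1(\Omega)$. Thus ${\cal T}(V_\Omega)\le{\cal T}(\Omega)$. Sampling functions in $C_c^\infty(\Omega)$ gives the opposite bound as $a\to0$, so ${\cal T}(V_\Omega)\to{\cal T}(\Omega)$. We also have
\begin{equation}
{\cal T}(\Omega)-{\cal J}(f)=\|w_\Omega-f\|_{H^1}^2\qquad(f\in H^1_0(\Omega)),\label{pyth}
\end{equation}
so that $Iw\to w_\Omega$ in $H^1$.

Given $\delta>0$, choose $f\in C_c^\infty(\Omega)$ with ${\cal J}(f)\ge{\cal T}(\Omega)-\delta$, and let $\psi$ be the distance from its support. As $\lambda\to\infty$, the continuum maximizers for the wall $\lambda\psi$ stay bounded in $H^1$. Their weak limits vanish off the support of $f$, and so lie in $H_0^1(\Omega)$. The continuum maximum is therefore at most ${\cal T}(\Omega)+\delta$ for some $\lambda$. Choose a trigonometric polynomial $U\ge\lambda\psi$ with $\int Uf^2\le\delta$. Interpolation and sampling give
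\[
\limsup_{a\to0}{\cal T}(U)\le{\cal T}(\Omega)+\delta,\qquad
\liminf_{a\to0}{\cal T}(V_\Omega+U)\ge{\cal T}(\Omega)-2\delta.
\]
By Eq.~(\ref{any}), the correlation functions for $V_\Omega$ and for $U$ differ in $L^1$ by at most $5c\delta$ as $a\to0$. The latter converge and $\delta$ is arbitrary, so the former converge too. The bound by Wick sums shows that the limits are integrable functions and determine a unique probability measure $\mu_\Omega$.

Since $V_\Omega+V_{\Omega'}=V_{\Omega\cap\Omega'}$, Eq.~(\ref{any}) becomes
\begin{equation}
\|S_n^\Omega-S_n^{\Omega'}\|_1\le c\,[{\cal T}(\Omega)+{\cal T}(\Omega')-2{\cal T}(\Omega\cap\Omega')].
\end{equation}
The trial function $\min(w_\Omega,w_{\Omega'})\in H_0^1(\Omega\cap\Omega')$ in Eq.~(\ref{pyth}) then gives Eq.~(\ref{shape}). In particular, equal torsion functions give equal measures.

Conversely, let $\mu_\Omega=\mu_{\Omega'}$. The limit of Eq.~(\ref{point}) gives $0\le w_\Omega\le c^2w_{\Omega'}$. Hence $w_\Omega\in H^1_0(\Omega')$ and ${\cal T}(\Omega)\le{\cal T}(\Omega')$. By symmetry the two maxima are equal, and uniqueness of the maximizer gives $w_\Omega=w_{\Omega'}$. This completes (II). Equality of the torsion functions means that $\Omega$ and $\Omega'$ differ by a set of capacity zero [20]. The obstacles invisible to the interacting field are thus exactly those invisible to the free field, at every coupling and temperature.

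Finally, let $\gamma>-\lambda_1(\Omega)$. Since $\int(If)^2\ge\int f^2-ca^2\int(\nabla f)^2$, the lowest lattice eigenvalue is at least $\lambda_1(\Omega)-o(1)$. So $D$ is bounded on $L^2$, and $D1=w+(1-\gamma)GD1$ is bounded. Condition (\ref{hyp}) therefore holds for small $a$. The remainder in Eq.~(\ref{asym}) is uniform in $a$, and $S_n$ converges for each $u$. By induction on $k$, every $S_{n,k}$ converges weakly, and Eq.~(\ref{asym}) holds in the limit. This completes (III). The integrated connected four-point function is $-u\int(D1)^4+O(u^2)$, and $D1\ge w/(1+B)$. So for nonempty $\Omega$ the limit is not Gaussian at small $u>0$.

In summary, the three-dimensional $\phi^4$ model with Dirichlet walls exists in every bounded open set with the bulk counterterm alone, and its dependence on the shape is controlled by one linear boundary value problem. Statements (I) and (II) hold on both sides of the transition. The expansion (III) covers $\gamma=0$ and the range $-\lambda_1<\gamma<0$ below it. We have not obtained an expansion for $\gamma\le-\lambda_1$. The constants in (I) and (II) also depend on the coupling and temperature in units of the size of the container, so the universal scaling limit of very large samples is not addressed.

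\end{document}
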